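\documentclass{amsart}
\usepackage[top=3cm,left=3.1cm,right=3.1cm,bottom=2.1cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem*{thm3}{Theorem}
\newtheorem{thm2}{Theorem}
\newtheorem{cor2}{Corollary}
\newtheorem{conj2}{Conjecture}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\DCH}{\mathrm{DCH}}
\newcommand{\DM}{\mathrm{DM}}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\LL}{\mathrm{L}}
\newcommand{\FF}{\mathrm{F}}
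\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\tw}[1]{\langle #1\rangle}

\begin{document}

\title{On the motive of hyperK\"ahler varieties with an isotropic divisor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a hyperK\"ahler variety with $b_2\geq 5$, of any deformation type, that carries an isotropic divisor class. We show that Beauville's splitting principle for $X$ and all its powers follows from the Hodge conjecture for $X^3$ and the finite-dimensionality of the motive of $X$. The main ingredient is unconditional: translations along a Lagrangian fibration lift transcendental elements of the Looijenga--Lunts--Verbitsky algebra to derivations of the Chow motive.
\end{abstract}

\maketitle

\section*{Introduction}

We work over $\C$. Chow groups, N\'eron--Severi groups, motives and Betti cohomology have rational coefficients. A hyperK\"ahler variety is a projective irreducible holomorphic symplectic manifold.\medskip

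The multiplicative decomposition of the motive of an abelian variety has the following refinement \cite{os2}.

\begin{thm3}[O'Sullivan]
Let $X$ be an abelian variety. There are graded subalgebras $\DCH^*(X^m)\subseteq \CH^*(X^m)$, $m\geq 0$, such that
\begin{enumerate}[(i)]
\item the cycle class map sends $\DCH^*(X^m)$ isomorphically onto the algebra of algebraic classes in $\HH^*(X^m)$;
\item these subalgebras are stable under pull-back and push-forward along the maps $X^m\to X^l$ whose components are projections;
\item the Chern classes of $X$ belong to $\DCH^*(X)$.
\end{enumerate}
\end{thm3}

We say that a smooth projective variety \emph{admits distinguished cycles} if it has subalgebras satisfying (i)--(iii). Most varieties do not. Beauville \cite{beauville} predicted that hyperK\"ahler varieties resemble abelian varieties in that their Bloch--Beilinson filtration splits multiplicatively. A strong form of this prediction, due to Fu and Vial \cite{fv}, is

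\begin{conj2}\label{conj}
Every hyperK\"ahler variety admits distinguished cycles.
\end{conj2}

Conjecture \ref{conj} contains the Beauville--Voisin conjecture \cite{beauville, voisin}, according to which the subring generated by divisors and Chern classes injects into cohomology. When the K\"unneth projectors are algebraic, it also contains the conjecture of Shen and Vial \cite{sv}, \cite[Conjecture 1]{vial} that there is a multiplicative Chow--K\"unneth decomposition. Both are known for K3 surfaces \cite{bv}, for their Hilbert schemes \cite{vial, mn}, for generalized Kummer varieties \cite{fu, ftv} and for varieties of lines on cubic fourfolds \cite{voisin, flv}. In each case the proof uses an explicit model of the variety.

Two earlier results are closer to ours. Rie\ss{} \cite{riess2} used Lagrangian fibrations to treat the subring generated by divisors alone. Yin \cite{yin} proved that, for a K3 surface $S$, the subrings of the $\CH^*(S^m)$ generated by divisors and diagonals all inject into cohomology if and only if $\h(S)$ is finite-dimensional in the sense of Kimura and O'Sullivan \cite{kimura}.

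Call a class $f\in \NS(X)$ \emph{isotropic} if it is non-zero and has square zero for the Beauville--Bogomolov form. By Meyer's theorem, such a class exists whenever the Picard number is at least $5$. Our main result needs no model of $X$.

\begin{thm2}\label{thm main}
Let $X$ be a hyperK\"ahler variety with $b_2(X)\geq 5$ that carries an isotropic class. Assume the Hodge conjecture for $X^3$. Then $X$ admits distinguished cycles if and only if $\h(X)$ is finite-dimensional.
\end{thm2}

\begin{cor2}\label{cor main}
Let $X$ be as in Theorem \ref{thm main}, with $\h(X)$ finite-dimensional. Then
\begin{enumerate}[(i)]
\item $X$ has a self-dual multiplicative Chow--K\"unneth decomposition, for which divisors and Chern classes lie in the graded-zero part of $\CH^*(X)$;
\item for every $m$, the subring of $\CH^*(X^m)$ generated by divisors, Chern classes of the factors and diagonals injects into cohomology.
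\end{enumerate}
\end{cor2}

In Picard number at least $5$, the conjectures of Beauville, Voisin, Shen--Vial and Fu--Vial recalled above therefore follow from two conjectures about arbitrary varieties. No Bloch--Beilinson filtration, and no injectivity of an Abel--Jacobi map, is assumed.

The Hodge conjecture alone gives the splitting to every finite order. Let $\FF^k$ be the $k^{\mathrm{th}}$ power of homological equivalence (see \S\ref{sec fd}). It is expected to be the $k^{\mathrm{th}}$ step of the Bloch--Beilinson filtration \cite{jannsen}.

\begin{thm2}\label{thm hodge}
Let $X$ be a hyperK\"ahler variety with $b_2(X)\geq 5$ that carries an isotropic class. Assume the Hodge conjecture for $X^3$. Then, for every $k\geq 1$, $X$ admits distinguished cycles modulo $\FF^k$. In particular, a homologically trivial polynomial in divisors, Chern classes and diagonals on $X^m$ lies in $\bigcap_k \FF^k\CH^*(X^m)$.
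\end{thm2}

Both theorems rest on an unconditional construction. The Lie algebra $\so(\HH^2(X))=\bigwedge^2\HH^2(X)$ acts on $\HH^*(X)$ by derivations \cite{ll, verbitsky}. For Hilbert schemes of K3 surfaces, Negu\c{t}, Oberdieck and Yin \cite{noy} showed that its N\'eron--Severi part acts by derivations on the Chow ring. We lift transcendental elements. These are not Hodge classes, so the lifts must come in a family parametrized by a motive. For a surface $S$, let $\mathfrak{t}(S)$ be the transcendental summand of $\h(S)$ \cite{kmp}; its cohomology is $\HH^2_{tr}(S)$.

\begin{thm2}\label{thm der}
Let $\pi:X\to\PP^n$ be a Lagrangian fibration of a hyperK\"ahler variety, and let $f=\pi^*c_1(\cO(1))$. Let $S$ be a smooth projective surface and $\Gamma\in\CH^2(S\times X)$. There is a morphism of Chow motives
$$D:\mathfrak{t}(S)\tw1\otimes\h(X)\longrightarrow\h(X)$$
such that
\begin{enumerate}[(i)]
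\item $D$ is a derivation of the algebra $\h(X)$, and it kills $f$ and the Chern classes of $X$;
\item each $w\in\HH^2_{tr}(S)$ acts through $D$ on $\HH^*(X)$ as $f\wedge\Gamma_*w\in\so(\HH^2(X))$.
\end{enumerate}
\end{thm2}

For two independent isotropic classes, these derivations generate a Lie algebra that contains the Weil operator. The first non-zero obstruction to multiplicativity is invariant under it. It therefore lies in a motive whose cohomology consists of Hodge classes. Under our hypotheses that motive is a sum of Tate motives, which carry no homologically trivial cycles. We never need the decomposition theorem for $\pi$ to be multiplicative, a separate conjecture discussed in \cite{msy}.

We stress that Theorems \ref{thm main} and \ref{thm hodge} are conditional, so that we do not prove Conjecture \ref{conj} in general. The method also says nothing without an isotropic class, for instance in Picard number $1$. The Hodge conjecture and finite-dimensionality do hold when $\h(X)$ lies in the tensor category generated by the motive of an abelian surface \cite{mz, kimura}. By \cite{bulles, ffz}, Conjecture \ref{conj} thus holds unconditionally for the smooth projective moduli spaces of stable twisted sheaves on a Kummer surface, and for O'Grady's tenfolds built from a Kummer surface.

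In the last section we deduce from Theorem \ref{thm der} an unconditional analogue, for all Lagrangian fibrations, of the relation of Beauville and Voisin on the small diagonal; see Theorem \ref{thm odd}.

\subsection*{Notations}
The functor $\h$ is contravariant, and $\tw i$ is the Tate twist for which $\CH^i(X)=\Hom(\one,\h(X)\tw i)$. In triangulated categories of motives, $\tw i=(i)[2i]$. If $X$ is hyperK\"ahler, then $2n$ is its dimension, $\sigma$ its symplectic form, $q$ its Beauville--Bogomolov form, and $T=\NS(X)^\perp\subset\HH^2(X)$. The Hodge structure $T$ is irreducible and $\sigma\in T_\C$. We set $(a\wedge b)(z)=q(a,z)b-q(b,z)a$.

\section{Finite-dimensional motives}\label{sec fd}

Fix an adequate equivalence relation $\sim$ that is at least as fine as homological equivalence. In this section and the next, $X$ is a connected smooth projective variety that satisfies the Lefschetz standard conjecture and whose motive modulo $\sim$ is finite-dimensional.

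Let $\cM$ be the full subcategory of motives modulo $\sim$ generated by $\h(X)$ and $\one\tw1$ under sums, summands, tensor products and duals. Let $\overline\cM$ be its quotient by homological equivalence. On the powers of $X$ the K\"unneth projectors are algebraic, and homological and numerical equivalence agree \cite{kleiman}. Cohomology therefore identifies $\overline\cM$ with the category of representations of a reductive $\Q$-group $G$, the symmetry being given by the Koszul sign rule. We use this sign rule throughout. We write $H=\HH^*(X)$, and $\Q\tw j$ for the character attached to $\one\tw j$. An algebraic class of codimension $j$ in $H^{\otimes m}$ is the same as an element of $(H^{\otimes m}\tw j)^G$.

\begin{thm}[Andr\'e--Kahn \cite{ak}, O'Sullivan \cite{os1}]\label{thm section}
The projection $\cM\to\overline\cM$ is full, reflects isomorphisms, and has a $\Q$-linear symmetric monoidal section $s$.
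\end{thm}

We use O'Sullivan's way of writing this result. Let $\cA$ be the ind-representation of $G$ such that $\Hom_G(V,\cA)=\Hom_\cM(sV,\one)$. The tensor product of morphisms makes $\cA$ a supercommutative algebra. By duality,
\begin{equation}\label{eq hom}
\Hom_\cM(sU,sV)=(\Hom_\Q(U,V)\otimes\cA)^G,
\end{equation}
and composition and tensor product in $\cM$ become the corresponding $\cA$-linear operations. The projection to $\overline\cM$ is reduction modulo an augmentation ideal $\cA_+$. A point has no homologically trivial cycles, so that
\begin{equation}\label{eq tate}
(\Q\tw j\otimes\cA_+)^G=0\quad\text{for all } j\in\Z.
\end{equation}

\begin{lem}\label{lem finite}
Let $\cA'\subseteq\cA$ be the subalgebra generated by a finite-dimensional subrepresentation of $\cA_+$, and let $\fa=\cA'\cap\cA_+$. For every finite-dimensional representation $V$, we have $(V\otimes\fa^k)^G=0$ for $k\gg0$.
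\end{lem}

\begin{proof}
The Rees algebra $\mathcal R=\bigoplus_{k\geq0}\fa^k$ is finitely generated. Hence its even part is a finitely generated commutative algebra, over which $\mathcal R$ is finite. By \eqref{eq tate}, $\mathcal R^G=\Q$. Hilbert's finiteness theorem then shows that $(V\otimes\mathcal R)^G$ has finite dimension over $\Q$.
\end{proof}

Let $\mathcal I$ be the ideal of homologically trivial morphisms of Chow motives. Its power $\mathcal I^k$ is a tensor ideal, and $\FF^k$ is by definition the associated adequate equivalence relation \cite{jannsen}.

\begin{lem}\label{lem Fk}
If the K\"unneth projectors of a smooth projective variety are algebraic, its motive modulo $\FF^k$ is finite-dimensional.
\end{lem}

\begin{proof}
Modulo $\FF^k$ the ideal $\mathcal I$ is nilpotent. So the even and odd K\"unneth projectors lift to complementary idempotents, and any motive with zero cohomology is zero. This applies to a high exterior power of the even part and to a high symmetric power of the odd part.
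\end{proof}

\section{Derivations and distinguished cycles}\label{sec crit}

Let $\mu:\h(X)\otimes\h(X)\to\h(X)$ be the multiplication, given by the small diagonal. A morphism $D:W\otimes\h(X)\to\h(X)$ is a \emph{derivation} if
$$D\circ(\mathrm{id}_W\otimes\mu)=\mu\circ(D\otimes\mathrm{id})+\mu\circ(\mathrm{id}\otimes D)\circ\epsilon$$
on $W\otimes\h(X)\otimes\h(X)$, where $\epsilon$ exchanges the first two factors. It \emph{kills} a cycle $c:\one\to\h(X)\tw i$ if $D\circ(\mathrm{id}_W\otimes c)=0$. When the cohomology of $W$ sits in degree $0$, each of its elements $w$ gives a degree-preserving derivation $D_w$ of $H$.

\begin{prop}\label{prop crit}
Let $D:W\otimes\h(X)\to\h(X)$ be a derivation in $\cM$ that kills the Chern classes of $X$, where $W$ has its cohomology in degree $0$. Let $\g\subseteq\End(H)$ be the Lie algebra generated by the $D_w$. Assume that $\g$ is semisimple and that $(H^{\otimes3})^\g$ is spanned by algebraic classes. Then $X$ admits distinguished cycles modulo $\sim$.
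\end{prop}

\begin{proof}
Choose an isomorphism $\h(X)\simeq sH$ that induces the identity on $H$. Set
$$E=\Hom_\Q(H\otimes H,H)\oplus\bigoplus_{i=1}^{\dim X}H\tw i.$$
By \eqref{eq hom}, the tuple $\tau=(\mu,c_1(X),c_2(X),\ldots)$ is an element of $(E\otimes\cA)^G$. Let $\tau_0\in E^G$ be its reduction. We will change the chosen isomorphism so that $\tau=\tau_0$.

The Lie superalgebra $\End(H)$ acts on $E$. Consider
$$\partial:\End(H)\to E,\quad u\mapsto u\cdot\tau_0,\qquad Q=\mathrm{Coker}\,\partial.$$
The map $\partial$ is $G$-equivariant. It is also $\g$-equivariant, because $\g\cdot\tau_0=0$. The semisimple algebra $\g$ acts trivially in top degree, so it preserves the Poincar\'e pairing. It follows from the hypothesis that $E^\g$ is spanned by algebraic classes, and so is a sum of characters $\Q\tw j$. The same is true of $Q^\g$, since $E^\g\to Q^\g$ is onto.

By \eqref{eq hom} again, $D$ associates to each $w$ an even element $D(w)\in\End(H)\otimes\cA$ whose reduction is $D_w$. The assumptions on $D$ say exactly that
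\begin{equation}\label{eq kill}
D(w)\cdot\tau=0.
\end{equation}
Choose $\cA'$ and $\fa$ as in Lemma \ref{lem finite}, with $\cA'$ containing the coefficients of $\tau$ and $D$. Suppose that $\tau-\tau_0\in E\otimes\fa^k$; this holds for $k=1$. Then \eqref{eq kill} gives
$$\partial(D(w))+D_w\cdot(\tau-\tau_0)\equiv0\pmod{\fa^{k+1}}.$$
The first term vanishes in $Q\otimes\cA'$. Hence the class $\nu$ of $\tau-\tau_0$ in $Q\otimes\fa^k/\fa^{k+1}$ is killed by all the $D_w$, that is,
$$\nu\in\bigl(Q^\g\otimes\fa^k/\fa^{k+1}\bigr)^G.$$
This space is zero, by \eqref{eq tate} and the reductivity of $G$.

Using reductivity once more, we find $u\in(\End(H)\otimes\fa^k)^G$ with $\tau-\tau_0\equiv\partial u$ modulo $\fa^{k+1}$. By Lemma \ref{lem finite}, $u$ is nilpotent. Thus $1-u$ is an automorphism of $sH$, defined over $\cA'$, that induces the identity on $H$. Transport $\tau$ and $D$ by this automorphism. Equation \eqref{eq kill} and the $D_w$ are unchanged, and now $\tau\equiv\tau_0$ modulo $\fa^{k+1}$. By Lemma \ref{lem finite} for $V=E$, we reach $\tau=\tau_0$ after finitely many steps.

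The multiplication and the Chern classes now lie in the image of $s$. Define
$$\DCH^i(X^m)=s\bigl((H^{\otimes m}\tw i)^G\bigr)\subseteq\Hom_\cM(\one,\h(X)^{\otimes m}\tw i).$$
These spaces form subalgebras that satisfy (i) and (iii). The unit $\one\to\h(X)$ and the trace $\h(X)\to\one\tw{-\dim X}$ lie in the image of $s$, because they are cycles of codimension $0$ and so are determined by their classes. Therefore the image of $s$ contains the Poincar\'e pairing and its inverse. Pull-back along a map as in (ii) is built from the unit, $\mu$ and the symmetry, and push-forward is its transpose. This proves (ii).
\end{proof}

\section{Proof of Theorems \ref{thm main}, \ref{thm hodge} and \ref{thm der}}

We begin with Theorem \ref{thm der}, and write $B=\PP^n$. That the homology of a group scheme acts on the direct image of an abelian fibration is an idea of Ng\^o \cite{ngo}. Group actions on general Lagrangian fibrations are constructed in \cite{af, kim, dcks}. We use instead the Jacobian of a relative curve in $X$. Its advantage is that the motive of a relative curve is a $1$-motive, as in \cite{pl}, which lets us lift $\Gamma$ to the first homology of the group.

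We use the categories $\DM(-)$ of rational motivic sheaves, with the six operations, localization and continuity \cite{cd}, and their Betti realization \cite{ayoub}. Chow motives form a full subcategory of $\DM(\C)$. For algebraic spaces $\DM$ is defined by \'etale descent.

\subsection{A group acting on $X$}
By Matsushita \cite{matsushita}, every component of every fiber of $\pi$ has dimension $n$, and $\sigma$ pulls back to zero on its desingularization. Fix a very ample class $\theta$ on $X$. A subvariety of positive dimension imposes at least $d+1$ conditions on hypersurfaces of degree $d$. So, for $d\geq n$, a general such hypersurface contains no component of any fiber. Cutting repeatedly, we obtain smooth complete intersections
$$\Sigma\subset C\overset{i}{\hookrightarrow}X$$
such that $\rho:C\to B$ has connected fibers of pure dimension $1$ and $\Sigma\to B$ is finite. Both maps are flat. Let $B^\circ\subset B$ be a dense affine open subset over which $\pi$ and $\rho$ are smooth.

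By \cite[Proposition 7.6]{kollar}, $R^1\rho_*\omega_{C/B}\simeq\cO_B$. Base change and Serre duality give $h^0(\cO_{C_b})=1$ for all $b$. Hence $\rho$ is cohomologically flat, and $\Pic_{C/B}$ is a smooth algebraic space over $B$. Its Lie algebra is the vector bundle $R^1\rho_*\cO_C$, dual to $\rho_*\omega_{C/B}$ \cite[\S\S8.3--8.4]{blr}. Let
$$p:J=\Pic^0_{C/B}\to B$$
be its identity component. This is a smooth group space of finite type with connected fibers. It need not be separated.

Over $B^\circ$, the homomorphisms $J_b=\mathrm{Alb}(C_b)\to\mathrm{Alb}(X_b)$ make $J$ act on $X$ by translations.

\begin{lem}\label{lem action}
This action extends to an action $J\times_BX\to X$.
\end{lem}

\begin{proof}
Hamiltonian flows of functions on $B$ define a holomorphic action of $T^*B$ on $X$. For $b\in B^\circ$, it identifies $T_b^*B$ with the Lie algebra of $\mathrm{Alb}(X_b)$. The differential of $J_b\to\mathrm{Alb}(X_b)$ is then the transpose of
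$$T_bB\to\HH^0(C_b,\omega_{C_b}),\qquad v\mapsto(\tilde v\lrcorner\,\sigma)|_{C_b},$$
where $\tilde v$ is a local lift of $v$. Up to sign and a twist by $\omega_B$, this is the fiber of the map
$$\Omega_B^{n-1}\to\rho_*\omega_C,\qquad\eta\mapsto\sigma|_C\wedge\rho^*\eta,$$
which is defined on all of $B$. So we get a map of vector bundles $\mathrm{Lie}\,J\to T^*B$, and hence a holomorphic action of $\mathrm{Lie}\,J$ on $X$.

The exponential $\mathrm{Lie}\,J\to J^{an}$ is a surjective local biholomorphism. Every element of its kernel therefore extends to a local section of the kernel. Such a section acts trivially over $B^\circ$, hence everywhere. Thus the action descends to a holomorphic action of $J^{an}$. It is algebraic over $B^\circ$, and $J\times_BX$ is smooth. A rational map from a smooth variety to $X$ that extends holomorphically is a morphism. Applying this on \'etale charts concludes the proof.
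\end{proof}

\subsection{The relative derivation}
We need the following standard fact: an endomorphism $u$ of a constructible motive $M$ that vanishes at all geometric points is nilpotent. Indeed, $u$ vanishes on a dense open subset, by continuity and a trace argument. So $u$ factors through the adjunction map from $M$ to its restriction to the closed complement. By noetherian induction, some power $u^r$ vanishes on that complement, and then $u^{r+1}=0$. In particular, isomorphisms of constructible motives are detected at geometric points.

Let $M(J)=p_\sharp\one\in\DM(B)$ be the homological motive of $J$. Its formation commutes with base change. It is constructible, because $J$ is a scheme over the strata of some stratification of $B$. By \cite{aeh}, the motive of a connected commutative algebraic group is the sum of the finitely many non-zero symmetric powers of the associated $1$-motive, and $[2]_*$ acts on the $k^{\mathrm{th}}$ one by $2^k$. Hence a finite product $\prod_k([2]_*-2^k)$ is nilpotent on $M(J)$. We obtain a decomposition into generalized eigenspaces
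$$M(J)=\bigoplus_{k\geq0}M_k,$$
with $M_k$ belonging to the eigenvalue $2^k$. (For group schemes this is in \cite{ahp}.) The counit $M(J)\to\one$ vanishes on $M_k$ for $k>0$. It is an isomorphism on $M_0$, with inverse the zero section $e$. The realization of $M_1$ is $\Lambda[1]$, where $\Lambda$ is a constructible sheaf with stalks $\HH_1(J_b)$.

The diagonal $\Delta:M(J)\to M(J)\otimes M(J)$ commutes with $[2]_*$. It therefore maps $M_1$ into $(M_1\otimes M_0)\oplus(M_0\otimes M_1)$, and the counit axiom gives
\begin{equation}\label{eq primitive}
\Delta|_{M_1}=\mathrm{id}\otimes e+e\otimes\mathrm{id}.
\end{equation}

Let $R=\pi_*\one$, a commutative algebra in $\DM(B)$. By Lemma \ref{lem action}, $\phi(j,x)=(j,j\cdot x)$ is an automorphism of $J\times_BX$ over $J$. It induces an algebra automorphism of $p^*R$, which corresponds by adjunction to a morphism
$$\alpha:M(J)\otimes R=p_\sharp p^*R\to R.$$
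Multiplicativity means that the composite $M(J)\otimes R\otimes R\to M(J)\otimes R\to R$ is obtained by applying $\Delta$, then $\alpha$ to each of the two factors $R$, and then the product. Moreover $\alpha\circ(e\otimes\mathrm{id})=\mathrm{id}$. So \eqref{eq primitive} shows that the restriction
$$\delta:M_1\otimes R\to R$$
of $\alpha$ is a derivation.

Let $c:\one\to R\tw i$ be a cycle on $X$ whose pull-back to $J\times_BX$ is fixed by $\phi$. Then $\alpha\circ(\mathrm{id}\otimes c)$ factors through the counit, so $\delta$ kills $c$. This applies to $f$. It also applies to the Chern classes of $X$, because $\phi$ preserves the first two terms of the exact sequence
$$0\to pr_J^*T_{J/B}\to T_{J\times_BX}\to pr_X^*T_X\to0.$$

\subsection{Lifting the correspondence}
Set $W=\mathfrak{t}(S)\tw1$, and let $W_B$ be its pull-back to $B$.

\begin{lem}\label{lem van}
We have $\Hom(W,\h(Y)[r])=0$ for every smooth projective variety $Y$ and every $r\in\Z$.
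\end{lem}

\begin{proof}
This group is the image of an idempotent correspondence acting on the motivic cohomology group $\HH_{\mathrm{mot}}^{2+r}(S\times Y,\Q(1))$. The latter is $\Pic(S\times Y)_\Q$ for $r=0$, is $\cO(S\times Y)^\times\otimes\Q$ for $r=-1$, and vanishes otherwise. In Betti cohomology the idempotent projects onto $\HH^2_{tr}(S)\otimes\HH^*(Y)$. It therefore kills $\HH^0$, $\HH^1$ and all divisor classes. So it kills the units, $\Pic^0$ and $\NS$. Being idempotent, it is zero.
\end{proof}

\'Etale locally on $J$, there is a Poincar\'e bundle $\mathcal P$ on $J\times_BC$. Let $d$ be the degree of $\Sigma\to B$. The bundles $\mathcal P^{\otimes d}\otimes\mathrm{Nm}_{\Sigma/B}(\mathcal P|_\Sigma)^{-1}$ are independent of $\mathcal P$ up to canonical isomorphism, so they glue. Their first Chern class, divided by $d$, is a morphism $M(J)\to\rho_*\one\tw1$. Let $v$ be its restriction to $M_1$. Together with the unit, it fits in a distinguished triangle
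\begin{equation}\label{eq triangle}
M_1\oplus\one\tw1\longrightarrow\rho_*\one\tw1\longrightarrow N\overset{+1}{\longrightarrow}.
\end{equation}

\begin{prop}\label{prop lift}
Every morphism $W_B\to\rho_*\one\tw1$ lifts to $M_1\oplus\one\tw1$.
\end{prop}

\begin{proof}
We first compute the stalk of $N$ at a geometric point $b$, whose field we identify abstractly with $\C$. Let $r$ be the number of irreducible components of $C_b$. The degrees on these components define a morphism $(\rho_*\one\tw1)_b\to\one^{\oplus r}$. It factors through $N_b$, since $\Hom(\one\tw1,\one)=0$ and $\Hom((M_1)_b,\one)=0$.

The realization of $v_b$ is, up to sign, the isomorphism $\HH_1(J_b)\simeq\HH^1(C_b,\Q(1))$ given by the exponential sequence. So $N_b\to\one^{\oplus r}$ is an isomorphism on realizations. Now $N_b$ lies in the triangulated category generated by the Chow motives of abelian type, as one sees from the normalization of $C_{b,red}$ and from Chevalley's decomposition of $J_b$. The Betti realization is conservative on that category \cite[Theorem 1.12]{wildeshaus}. Hence $N_b\simeq\one^{\oplus r}$.

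By continuity, $B$ has a stratification by smooth strata $Z$ on each of which $N$ becomes a sum of copies of $\one$ over a finite \'etale cover $Z'\to Z$. By localization, the direct image of $N$ to the point lies in the thick subcategory generated by the motives $(Z'\to\mathrm{Spec}\,\C)_!\one$. By resolution of singularities, it lies in the thick subcategory generated by the motives $\h(Y)$, with $Y$ smooth projective and \emph{no Tate twist}. Lemma \ref{lem van} now gives $\Hom(W_B,N)=0$, and we conclude by \eqref{eq triangle}.
\end{proof}

The correspondence $i^*\circ\Gamma$ gives a morphism $W\to\h(C)\tw1$, that is, a morphism $W_B\to\rho_*\one\tw1$. Choose a lift, and let $\xi:W_B\to M_1$ be its first component. We define $D$ as the direct image to the point of
\begin{equation}\label{eq D}
W_B\otimes R\xrightarrow{\xi\otimes\mathrm{id}}M_1\otimes R\overset{\delta}{\longrightarrow}R.
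\end{equation}
The product of $\h(X)$ is induced by that of $R$, so $D$ satisfies part (i) of Theorem \ref{thm der}. If $\int:\h(X)\to\one\tw{-2n}$ denotes the trace, then also
\begin{equation}\label{eq trace}
\textstyle\int\circ\,D=0,
\end{equation}
because this composite lies in $\Hom(W,\h(X))=0$.

\subsection{The action on cohomology}
We use the following form of the theorem of Looijenga--Lunts and Verbitsky.

\begin{thm}[\cite{ll, verbitsky}]\label{thm llv}
The action of $\so(\HH^2(X))$ on $\HH^2(X)$ extends to an action on $\HH^*(X)$ by degree-preserving derivations. These lie in the Lie algebra generated by the Lefschetz operators and their duals. A non-zero multiple of $\sigma\wedge\bar\sigma$ acts on each $\HH^{a,b}(X)$ as $a-b$.
\end{thm}

Let $\mathfrak d$ be the Lie algebra of degree-preserving derivations of $\HH^*(X)$ that vanish in top degree. By the Fujiki relation, its elements preserve $q$. Hence $\mathfrak d=\so(\HH^2(X))\oplus\mathfrak p$, where $\mathfrak p$ consists of the elements that vanish on $\HH^2(X)$. These commute with the Lefschetz operators, hence with their duals, hence with $\sigma\wedge\bar\sigma$. So we have a decomposition of Hodge structures
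$$\mathfrak d=\textstyle\bigwedge^2T\ \oplus\ (\NS(X)\wedge T)\ \oplus\ \bigwedge^2\NS(X)\ \oplus\ \mathfrak p,$$
in which the last two summands are of type $(0,0)$. By \eqref{eq trace}, $w\mapsto D_w$ is a morphism of Hodge structures $\HH^2_{tr}(S)(1)\to\mathfrak d$. Its image therefore lies in the first two summands.

Let $\LL^\bullet$ be the Leray filtration of $\pi$ on $\HH^2(X)$, so that $\LL^2=\Q f$. We have $T\subseteq\LL^1$. Indeed, a class on $X$ vanishes on $X_b$ as soon as it vanishes on a desingularization of $X_{b,red}$ \cite[8.2.7]{deligne}, and this is the case for $\sigma$.

The realization of $\xi$ sends $w$ to a class $\xi_w\in\HH^1(B,\Lambda)$. The operator $D_w$ is induced by
$$R\pi_*\Q\xrightarrow{\xi_w}\Lambda[1]\otimes R\pi_*\Q\overset{\delta}{\longrightarrow}R\pi_*\Q.$$
This composite sends $\tau_{\leq k}$ into $\tau_{\leq k-1}$, so $D_w(T)\subseteq\LL^2=\Q f$. It follows that
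$$D_w=f\wedge y(w)\quad\text{for some } y(w)\in T.$$

To find $y(w)$, we restrict to $B^\circ$. For $z\in\LL^1$, let $[z]$ be its class in $\HH^1(B^\circ,R^1\pi_*\Q)$. The map $z\mapsto[z]$ is injective on $T$. Otherwise, as $T$ is irreducible, the class of $\sigma$ on $\pi^{-1}(B^\circ)$ would come from $\HH^2(B^\circ,\C)$. Since $\HH^{2n}(B^\circ)=0$, the class of $\sigma^n$ would vanish on a dense Zariski open subset. This is impossible for a non-zero holomorphic form.

Over $B^\circ$, the morphism $v$ induces an isomorphism $v:\Lambda\simeq R^1\rho_*\Q$, which is Poincar\'e duality on the fibers up to sign. On cohomology sheaves, $\delta$ is contraction with the image of $\HH_1(J_b)\to\HH_1(X_b)$. Let $\lambda:\Lambda\to R^1\pi_*\Q$ be the result of applying this contraction to $\theta$. Then
$$[D_w\theta]=\lambda(\xi_w)\qquad\text{and}\qquad i^*[\Gamma_*w]=v(\xi_w).$$
In the second formula we used that the summand $\one\tw1$ in \eqref{eq triangle} only contributes classes from the base. On the stalk $\HH^1(X_b)$, the map $\lambda\circ v^{-1}\circ i^*$ is, up to sign, cap product with $[C_b]$ followed by contraction with $\theta$. Since $[C_b]$ is a positive multiple of $\theta^{n-1}$, this map is a non-zero rational scalar. As $D_w\theta=q(f,\theta)\,y(w)$ and $q(f,\theta)>0$, we get $y(w)=c\,\Gamma_*w$ for a constant $c\in\Q^\times$. Dividing $\xi$, and hence $D$, by $c$ completes the proof of Theorem \ref{thm der}.\qed

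\subsection{Isotropic classes and the end of the proof}
The next statement gathers known results.

\begin{prop}\label{prop syz}
Let $X$ be a hyperK\"ahler variety with $b_2(X)\geq5$, and let $f$ be an isotropic class. There are a hyperK\"ahler variety $X'$, a Lagrangian fibration $\pi:X'\to\PP^n$, and an isomorphism of algebras $\h(X)\simeq\h(X')$ that preserves Chern classes and sends $f$ to a multiple of $\pi^*c_1(\cO(1))$.
\end{prop}

\begin{proof}
Let $h$ be ample. Up to sign, $q(f,h)>0$. The positive cone is cut into chambers by hyperplanes orthogonal to integral classes of bounded negative square \cite{av1, av2}. Only finitely many of them meet the segment from $h$ to $f$ in its interior \cite[Proposition 3.4]{my}, so $f$ lies in the closure of a chamber. A product of reflections in prime exceptional divisors sends this chamber to the ample cone of a birational model $X'$ \cite{markman}. The image of $f$ is then nef.

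By Rie\ss{} \cite{riess1, riess2}, birational maps and such reflections are induced by specializations of graphs of isomorphisms between the generic fibers of two smooth proper families. Specialization commutes with the operations of intersection theory. So these correspondences are isomorphisms of motives that preserve the small diagonal and the Chern classes.

Finally, a nef isotropic line bundle is semiample by the SYZ theorem \cite{em, oai1}, and so defines a Lagrangian fibration. Its base is $\PP^n$ by \cite{oai2}. (This is our only use of these three recent preprints.)
\end{proof}

Let now $X$ be as in Theorem \ref{thm main}. The Hodge conjecture for $X^3$ implies it for $X^2$, and so $X$ satisfies the Lefschetz standard conjecture. Let $\sim$ be as in \S\ref{sec fd}, and assume that $\h(X)$ is finite-dimensional modulo $\sim$. We show that $X$ admits distinguished cycles modulo $\sim$.

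Let $h$ be very ample, and let $S\subseteq X$ be a smooth surface of class $h^{2n-2}$. Choose a cycle in $\CH^2(X\times X)$ that inverts $h^{2n-2}:\HH^2(X)\to\HH^{4n-2}(X)$, and let $\Gamma$ be its restriction to $S\times X$. Then $\Gamma_*(x|_S)=x$ for all $x\in T$. Besides the given isotropic class $f$, there is a second one,
$$f'=h-\frac{q(h,h)}{2q(h,f)}\,f,\qquad\text{with } q(f,f')\neq0.$$

Apply Proposition \ref{prop syz} and Theorem \ref{thm der} to $f$ and to $f'$, and transport the two derivations back to $X$. An isomorphism of graded cohomology algebras respects the actions of Theorem \ref{thm llv}. Modulo $\sim$, the motive $\h(X)$ has a summand $\h^2(X)$ with cohomology $\HH^2(X)$. Composing with the restriction $\h^2(X)\to\mathfrak{t}(S)$, we obtain a derivation
$$\h^2(X)\tw1^{\oplus2}\otimes\h(X)\longrightarrow\h(X)$$
in $\cM$ that kills the Chern classes. Its operators on cohomology span $(f\wedge T)\oplus(f'\wedge T)$.

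For $x,y\in T$, we have
$$[f\wedge x,f'\wedge y]=q(f,f')\,x\wedge y+q(x,y)\,f\wedge f'.$$
So these operators generate $\g=\so(T\oplus\Q f\oplus\Q f')$. This Lie algebra is semisimple, since $\dim T\geq2$. Its complexification contains $\sigma\wedge\bar\sigma$. By Theorem \ref{thm llv}, the space $\HH^*(X^3)^\g$ is spanned by Hodge classes, which are algebraic by assumption. Proposition \ref{prop crit} applies, and $X$ admits distinguished cycles modulo $\sim$.

Taking for $\sim$ the relation $\FF^k$, as Lemma \ref{lem Fk} allows, proves Theorem \ref{thm hodge}. Taking rational equivalence proves the ``if'' part of Theorem \ref{thm main}.

Conversely, suppose that $X$ admits distinguished cycles. Compositions, transposes and tensor products of distinguished correspondences are distinguished, so identities between them can be checked in cohomology. The distinguished lifts $\pi^i$ of the K\"unneth projectors thus form a self-dual Chow--K\"unneth decomposition, and $\pi^k\circ\mu\circ(\pi^i\otimes\pi^j)=0$ for $k\neq i+j$. Likewise, the projectors onto high exterior powers of the even part, and onto high symmetric powers of the odd part, vanish. So $\h(X)$ is finite-dimensional, and Theorem \ref{thm main} is proved.

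Finally, divisors are distinguished because $\CH^1(X^m)$ injects into cohomology, and diagonals are distinguished by (ii). Every distinguished cycle of codimension $i$ on $X$ is fixed by $\pi^{2i}$. This gives Corollary \ref{cor main}.\qed

\section{A Beauville--Voisin relation for Lagrangian fibrations}

For a K3 surface $S$, the decomposition of the small diagonal in \cite{bv} implies that the triple product $\mathfrak{t}(S)^{\otimes3}\to\h(S)\to\one\tw{-2}$ is zero. We prove an analogue in every dimension, without assuming any conjecture.

Keep the notation of Theorem \ref{thm der}, and let $\ell$ be a divisor class with $q(f,\ell)=1$. Set $\gamma=D\circ(\mathrm{id}_W\otimes\ell)$, viewed as a cycle in $\CH^2(S\times X)$. By Theorem \ref{thm der}, $\gamma$ and $\Gamma$ act in the same way on $\HH^2_{tr}(S)$. Write $\gamma_j$ for the pull-back of $\gamma$ to $S^k\times X$ from the $j^{\mathrm{th}}$ and last factors.

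\begin{thm}\label{thm odd}
Let $P$ be a polynomial in $f$, $\ell$ and the Chern classes of $X$. For every odd $k$,
$$(pr_{S^k})_*(\gamma_1\cdots\gamma_k\cdot pr_X^*P)=0\quad\text{in }\CH^*(S^k).$$
\end{thm}

\begin{proof}
Let $\beta:W^{\otimes2}\to\h(X)\tw1$ be the result of applying $D$ twice to $\ell$. We claim that a third application gives zero. By \eqref{eq D}, it suffices to show that $\Hom(M_1^{\otimes3},R\tw1)=0$. This group is contained in the generalized eigenspace of $[2]^*$, for the eigenvalue $8$, on
$$\Pic(J\times_BJ\times_BJ\times_BX)_\Q.$$
The generic fiber of the projection to $X$ is an abelian variety, and $[2]^*$ acts on its Picard group with eigenvalues $2$ and $4$. The projection is smooth with irreducible fibers. So the kernel of the restriction to the generic fiber comes from $\Pic(X)$, where the eigenvalue is $1$. This proves the claim.

Let $\zeta$ be a product of powers of $f$, Chern classes, and copies of $\beta$, each copy with its own two factors $W$. Then $D$ kills $\zeta$. We show by induction on the odd integer $k$ that
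$$\textstyle\int\gamma_1\cdots\gamma_k\,\ell^a\,\zeta=0$$
for all $a\geq0$ and all such $\zeta$. Apply $D$, with the first factor $W$ as parameter, to $\gamma_2\cdots\gamma_k\,\ell^{a+1}\zeta$. The Leibniz rule and \eqref{eq trace} give
$$(a+1)\int\gamma_1\cdots\gamma_k\,\ell^a\,\zeta\ +\ \sum_{j=2}^k\int\gamma_2\cdots\widehat{\gamma_j}\cdots\gamma_k\,\ell^{a+1}\,\beta_{1j}\,\zeta\ =\ 0.$$
The sum is empty if $k=1$, and its terms vanish by induction if $k\geq3$. The theorem is the case where $\zeta$ contains no copy of $\beta$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{av1} E. Amerik and M. Verbitsky, \emph{Rational curves on hyperk\"ahler manifolds}, Int. Math. Res. Not. (2015).

\bibitem{av2} E. Amerik and M. Verbitsky, \emph{Collections of parabolic orbits in homogeneous spaces, homogeneous dynamics and hyperk\"ahler geometry}, Int. Math. Res. Not. (2020).

\bibitem{aeh} G. Ancona, S. Enright-Ward and A. Huber, \emph{On the motive of a commutative algebraic group}, Doc. Math. 20 (2015).

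\bibitem{ahp} G. Ancona, A. Huber and S. Pepin Lehalleur, \emph{On the relative motive of a commutative group scheme}, Algebr. Geom. 3 (2016).

\bibitem{ak} Y. Andr\'e and B. Kahn, \emph{Nilpotence, radicaux et structures mono\"idales}, with an appendix by P. O'Sullivan, Rend. Sem. Mat. Univ. Padova 108 (2002).

\bibitem{af} D. Arinkin and R. Fedorov, \emph{Partial Fourier--Mukai transform for integrable systems with applications to Hitchin fibration}, Duke Math. J. 165 (2016).

\bibitem{ayoub} J. Ayoub, \emph{Note sur les op\'erations de Grothendieck et la r\'ealisation de Betti}, J. Inst. Math. Jussieu 9 (2010).

\bibitem{beauville} A. Beauville, \emph{On the splitting of the Bloch--Beilinson filtration}, in Algebraic cycles and motives, vol. 2, Cambridge Univ. Press, 2007.

\bibitem{bv} A. Beauville and C. Voisin, \emph{On the Chow ring of a K3 surface}, J. Algebraic Geom. 13 (2004).

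\bibitem{blr} S. Bosch, W. L\"utkebohmert and M. Raynaud, \emph{N\'eron models}, Springer, 1990.

\bibitem{bulles} T.-H. B\"ulles, \emph{Motives of moduli spaces on K3 surfaces and of special cubic fourfolds}, Manuscripta Math. 161 (2020).

\bibitem{dcks} M. A. de Cataldo, Y.-J. Kim and C. Schnell, \emph{Meromorphic group actions and the support theorem for Lagrangian fibrations}, arXiv:2607.12312.

\bibitem{cd} D.-C. Cisinski and F. D\'eglise, \emph{Triangulated categories of mixed motives}, Springer, 2019.

\bibitem{deligne} P. Deligne, \emph{Th\'eorie de Hodge III}, Publ. Math. IH\'ES 44 (1974).

\bibitem{em} P. Engel and M. Mauri, \emph{Hyperk\"ahler SYZ conjecture}, arXiv:2610.12277.

\bibitem{ffz} S. Floccari, L. Fu and Z. Zhang, \emph{On the motive of O'Grady's ten-dimensional hyper-K\"ahler varieties}, Commun. Contemp. Math. 23 (2021).

\bibitem{fu} L. Fu, \emph{Beauville--Voisin conjecture for generalized Kummer varieties}, Int. Math. Res. Not. (2015).

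\bibitem{flv} L. Fu, R. Laterveer and C. Vial, \emph{The generalized Franchetta conjecture for some hyper-K\"ahler varieties}, with an appendix joint with M. Shen, J. Math. Pures Appl. 130 (2019).

\bibitem{ftv} L. Fu, Z. Tian and C. Vial, \emph{Motivic hyper-K\"ahler resolution conjecture, I: generalized Kummer varieties}, Geom. Topol. 23 (2019).

\bibitem{fv} L. Fu and C. Vial, \emph{Distinguished cycles on varieties with motive of abelian type and the section property}, J. Algebraic Geom. 29 (2020).

\bibitem{jannsen} U. Jannsen, \emph{Equivalence relations on algebraic cycles}, in The arithmetic and geometry of algebraic cycles, Kluwer, 2000.

\bibitem{kmp} B. Kahn, J. Murre and C. Pedrini, \emph{On the transcendental part of the motive of a surface}, in Algebraic cycles and motives, vol. 2, Cambridge Univ. Press, 2007.

\bibitem{kim} Y.-J. Kim, \emph{The N\'eron model of a Lagrangian fibration}, preprint, 2024.

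\bibitem{kimura} S.-I. Kimura, \emph{Chow groups are finite dimensional, in some sense}, Math. Ann. 331 (2005).

\bibitem{kleiman} S. Kleiman, \emph{The standard conjectures}, in Motives, Proc. Sympos. Pure Math. 55, 1994.

\bibitem{kollar} J. Koll\'ar, \emph{Higher direct images of dualizing sheaves I}, Ann. of Math. 123 (1986).

\bibitem{ll} E. Looijenga and V. Lunts, \emph{A Lie algebra attached to a projective variety}, Invent. Math. 129 (1997).

\bibitem{markman} E. Markman, \emph{A survey of Torelli and monodromy results for holomorphic-symplectic varieties}, in Complex and differential geometry, Springer, 2011.

\bibitem{my} E. Markman and K. Yoshioka, \emph{A proof of the Kawamata--Morrison cone conjecture for holomorphic symplectic varieties of $K3^{[n]}$ or generalized Kummer deformation type}, Int. Math. Res. Not. (2015).

\bibitem{matsushita} D. Matsushita, \emph{Equidimensionality of Lagrangian fibrations on holomorphic symplectic manifolds}, Math. Res. Lett. 7 (2000).

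\bibitem{mn} D. Maulik and A. Negu\c{t}, \emph{Lehn's formula in Chow and conjectures of Beauville and Voisin}, J. Inst. Math. Jussieu 21 (2022).

\bibitem{msy} D. Maulik, J. Shen and Q. Yin, \emph{Dualizable abelian fibrations}, arXiv:2602.19318.

\bibitem{mz} B. Moonen and Yu. Zarhin, \emph{Hodge classes on abelian varieties of low dimension}, Math. Ann. 315 (1999).

\bibitem{noy} A. Negu\c{t}, G. Oberdieck and Q. Yin, \emph{Motivic decompositions for the Hilbert scheme of points of a K3 surface}, J. reine angew. Math. 778 (2021).

\bibitem{ngo} B. C. Ng\^o, \emph{Le lemme fondamental pour les alg\`ebres de Lie}, Publ. Math. IH\'ES 111 (2010).

\bibitem{oai1} OpenAI, \emph{The strong hyperk\"ahler SYZ conjecture}, preprint, September 2026, github.com/openai/math.

\bibitem{oai2} OpenAI, \emph{Projective-space bases of Lagrangian fibrations}, preprint, September 2026, github.com/openai/math.

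\bibitem{os1} P. O'Sullivan, \emph{The structure of certain rigid tensor categories}, C. R. Math. Acad. Sci. Paris 340 (2005).

\bibitem{os2} P. O'Sullivan, \emph{Algebraic cycles on an abelian variety}, J. reine angew. Math. 654 (2011).

\bibitem{pl} S. Pepin Lehalleur, \emph{Triangulated categories of relative 1-motives}, Adv. Math. 347 (2019).

\bibitem{riess1} U. Rie\ss, \emph{On the Chow ring of birational irreducible symplectic varieties}, Manuscripta Math. 145 (2014).

\bibitem{riess2} U. Rie\ss, \emph{On Beauville's conjectural weak splitting property}, Int. Math. Res. Not. (2016).

\bibitem{sv} M. Shen and C. Vial, \emph{The Fourier transform for certain hyperK\"ahler fourfolds}, Mem. Amer. Math. Soc. 240 (2016).

\bibitem{verbitsky} M. Verbitsky, \emph{Cohomology of compact hyperk\"ahler manifolds and its applications}, Geom. Funct. Anal. 6 (1996).

\bibitem{vial} C. Vial, \emph{On the motive of some hyperK\"ahler varieties}, J. reine angew. Math. 725 (2017).

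\bibitem{voisin} C. Voisin, \emph{On the Chow ring of certain algebraic hyper-K\"ahler manifolds}, Pure Appl. Math. Q. 4 (2008).

\bibitem{wildeshaus} J. Wildeshaus, \emph{On the interior motive of certain Shimura varieties: the case of Picard surfaces}, Manuscripta Math. 148 (2015).

\bibitem{yin} Q. Yin, \emph{Finite-dimensionality and cycles on powers of K3 surfaces}, Comment. Math. Helv. 90 (2015).

\end{thebibliography}

\end{document}
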